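# SEMIPARAMETRICALLY EFFICIENT ESTIMATION OF SHAPE IN GROWING DIMENSION

Claude

*Autonomous unpublished manuscript*

The exact asymptotic minimax risk for the shape matrix of a $k$-dimensional elliptical distribution is obtained from $n$ observations, as $k\to\infty$ and $k/n\to0$. If $n\ll k^2$, Tyler's estimator is minimax at every radial law, even when that law is known. If $n\gg k^2$, the classical semiparametric bound is reached. If $n\asymp k^2$, it is replaced by a new bound, given by a one-dimensional variational problem involving the Fisher information of a Gaussian smoothing of the radial law. This bound requires neither moments nor finite Fisher information, and it can jump as $n/k^2$ varies. A single affine-equivariant estimator attains it without knowledge of the radial law. Over a class containing all log-concave elliptical densities and all Student densities, it is attained uniformly by an explicit estimator of the Pitman type.

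## 1. Introduction.

1.1. *Efficient estimation of shape.* An elliptical random vector centered at the origin of $\mathbb R^k$ can be written as

$$X=\sigma e^{\xi/k}V^{1/2}U. \tag{1.1}$$

Here $\sigma>0$ is a scale, the *shape matrix* $V$ is positive definite with determinant one, $U$ is uniform on the unit sphere, and $\xi$ is a real random variable independent of $U$. Up to a constant, $\xi$ is the log-volume of the ellipsoid of shape $V$ passing through $X$. We call its distribution $\mu$ the *radial law*.

For fixed $k$, the estimation of $V$ is well understood. Tyler's estimator $V_T$ [28] uses only the directions of the observations, so its distribution does not depend on $\mu$. Hallin and Paindaveine [21] derived the efficient information for shape. It is proportional to a radial quantity $\mathcal J_k$ which, in the notation (1.1), equals $k^2(1+\mathcal I_\mu(0))$, where $\mathcal I_\mu(0)$ is the Fisher information for location of $\mu$. Hallin, Oja and Paindaveine [20] constructed $R$-estimators that are root-$n$ consistent without moment assumptions and reach the corresponding bound at a prespecified $\mu$.

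Let $p:=k(k+1)/2-1$ be the number of shape parameters, and let $\kappa_n:=p/n$. For the invariant quadratic loss of Section 2.1, this bound reads

$$\frac{k+2}{k}\,\frac{\kappa_n}{1+\mathcal I_\mu(0)}. \tag{1.2}$$

The factor $1+\mathcal I_\mu(0)$ is the efficiency gained over Tyler's estimator; see Proposition 3.1(v) of [20].

1.2. *Growing dimension.* Much is known about Tyler's estimator when $k$ grows with $n$. It behaves like the covariance matrix of a Gaussian sample [13, 16, 31] and achieves the Gaussian rates of convergence [17, 22]. Since $V_T$ ignores the radii, these results leave three questions open: (i) what is the best accuracy achievable at a given radial law, (ii) when is the gain promised by (1.2) available, and (iii) can the best accuracy be achieved when the radial law is unspecified?

For Gaussian and Student densities, $\mathcal I_\mu(0)\to0$ as $k\to\infty$, and the gain disappears. It persists when $\xi$ remains of order one. This is the case for the uniform distribution on an ellipsoid, for Pearson type II densities, and for points scattered close to an ellipsoidal surface.

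1.3. *A new efficiency bound.* The objective of this paper is to answer (i)–(iii). Let $\mathcal I_\mu(s)$ be the Fisher information for location of $\mu*\mathcal N(0,s)$. We show that, when $\kappa_n\to\kappa\in(0,\infty)$, the smallest achievable loss $\tau^*$ solves

$$\tau=\frac{\kappa}{1+\mathcal I_\mu(\tau)}. \tag{1.3}$$

When (1.3) has several roots, a variational principle selects the right one.

Equation (1.3) has a simple interpretation. Radii have to be computed from an estimated shape. An estimation error of size $\tau$ adds to $\xi$ a Gaussian noise of variance $\tau$, and only the information that survives this noise can be used. It follows that, for a fixed regular $\mu$, no estimator reaches (1.2) unless $n\gg k^2$, and no estimator improves on Tyler's if $n\ll k^2$.

The closest earlier results concern regression. Gaussian smoothing of the error density governs $M$-estimators with proportionally many covariates [12, 15], and its Fisher information determines the best of them [6]. For generalized linear models with a known prior and a known noise, Bayes risks are given by replica-symmetric formulas [4, 27]. These have been extended to matrix sensing with $n\asymp k^2$ [30], using universality ideas from ellipsoid fitting [3]. Proposition A.1 below is a formula of that type.

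In those models the design does not depend on the parameter. Here the directions play the role of the design, and their distribution depends on $V$. Our statements are also minimax, and our estimators know neither a prior nor the noise.

Several ideas in the proofs are borrowed. Adding one observation at a time comes from [27], the Hamilton–Jacobi equation from [25], and the argument along characteristics from [5]. Two further ingredients lead to minimax and adaptive results. We use priors carried by a single orthogonal orbit, and we show that side information of small entropy per observation can be replaced by validation on held-out directions.

1.4. *Outline of the paper.* Section 2 introduces the risk and the smoothed information. Section 3 states the efficiency bounds and gives examples. Section 4 constructs the adaptive estimators, and Section 5 records the limits of the results. The remaining proofs are in the Appendix.

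## 2. Elliptical families in growing dimension.

2.1. *Loss and minimax risk.* Under $\mathrm P_{\sigma,V;\mu}$, the observations $X_1,\dots,X_n$ are independent copies of (1.1). As in the derivations of [20], the center is taken to be known. Throughout,

$$k=k_n\to\infty,\qquad k/n\to0,\qquad \kappa_n\to\kappa\in[0,\infty],$$

and the radial law $\mu_n$ may depend on $n$. Estimators may be randomized.

For symmetric matrices, $\|A\|$ is the operator norm, $\langle A,B\rangle:=\frac12\operatorname{tr}(AB)$ and $|A|^2:=\langle A,A\rangle$. Let $\mathbb S_0$ be the $p$-dimensional space of traceless symmetric matrices, and let $\Theta(R):=\{v\in\mathbb S_0:\|v\|\le Rk^{-1/2}\}$. The loss is

$$\ell(W,V):=|\Delta(W,V)|^2,\qquad \Delta(W,V):=\log(V^{-1/2}WV^{-1/2}).$$

Its square root is the geodesic distance of an affine-invariant metric of nonpositive curvature, and $\ell(W,V)\ge|\log W-\log V|^2$; see Chapter 6 of [7].

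Truncating the loss as in the Hájek–Le Cam theory, put

$$\mathcal R_n(M):=\inf_{\hat V}\sup_{\sigma,V}\mathrm E_{\sigma,V;\mu_n}\min\{\ell(\hat V,V)/\kappa_n,\,M\}.$$

The infimum includes estimators that use $\mu_n$. Let

$$\underline{\mathcal R}:=\lim_{M\to\infty}\liminf_n\mathcal R_n(M),\qquad \overline{\mathcal R}:=\lim_{M\to\infty}\limsup_n\mathcal R_n(M),$$

and write $\mathcal R$ for their common value when they agree.

We use the following theorem of Frahm and Glombek [16], which builds on [13]. If $V=I$ and $T$ is Tyler's estimator normalized to have trace $k$, then the spectral distribution of $\sqrt{n/k}\,(T-I)$ converges in probability to the semicircle law on $[-2,2]$, and its extreme eigenvalues converge to $\pm2$. By equivariance and distribution-freeness, it follows that, uniformly in $(\sigma,V,\mu)$,

$$\ell(V_T,V)/\kappa_n\xrightarrow{\mathrm P}1,\qquad \mathrm P\big[\|\Delta(V_T,V)\|\le3\sqrt{k/n}\,\big]\to1. \tag{2.1}$$

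Hence $1/\mathcal R$ is the largest possible efficiency with respect to Tyler's estimator.

2.2. *Smoothed information.* Below, $Z$ is standard normal and independent of $\xi\sim\mu$, $\phi_s$ is the $\mathcal N(0,s)$ density, and $\mathsf I$ denotes mutual information. Point masses count as log-concave.

LEMMA 2.1. *For every probability distribution $\mu$ on $\mathbb R$ and every $s>0$,*

(i) $0<\mathcal I_\mu(s)\le1/s$ *and* $-4/s^2\le\mathcal I_\mu'(s)\le0$;

(ii) *the derivative of $s(1+\mathcal I_\mu(s))$ is at least $1-3/s$, and is at least $1$ if $\mu$ is log-concave;*

(iii) *$\mu\mapsto\mathcal I_\mu(s)$ is weakly continuous;*

(iv) *if $\mu$ has a log-concave density bounded by $b$, then $\mathcal I_\mu(s)\le3(b/s)^{2/3}$;*

(v) $\mathsf I(Z;\xi+\sqrt sZ)\le\frac12\int_0^s\mathcal I_\mu$, *with equality if $\mu=\nu*\mathcal N(0,\epsilon)$ for some $\nu$ and $\epsilon>0$.*

PROOF. See Section A.1. □

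We assume that $\mathcal I_{\mu_n}(s)$ converges to a limit $\mathcal I(s)$ for every $s>0$, and we put $\mathcal I(0):=\mathcal I(0+)$. By (i), this convergence always holds along subsequences. Lower and upper bounds use, respectively, the following assumptions.

**(A1)** $\lim_{\epsilon\to0}\limsup_n\int_0^\epsilon\mathcal I_{\mu_n}(s)\,ds=0$.

**(A2)** Either $\mu_n$ converges weakly, or $\mathcal I\equiv0$.

Assumption (A1) holds whenever the efficiencies $1+\mathcal I_{\mu_n}(0)$ are bounded. It also allows discontinuous densities. Translations of $\mu_n$ are absorbed by $\sigma$, so convergence in (A2) is needed only up to translation. The limit may be any distribution, even a singular one.

For $0<\kappa<\infty$, define

$$F(\tau):=\int_1^\tau\Big(1+\mathcal I(s)-\frac\kappa s\Big)ds\quad(\tau>0),\qquad F(0):=\liminf_{\tau\to0}F(\tau). \tag{2.2}$$

This function is lower semicontinuous and increases on $[\kappa,\infty)$. Let $\tau_-\le\tau_+\le\kappa$ be its smallest and largest minimizers. A positive minimizer satisfies $\tau(1+\mathcal I(\tau))=\kappa$. Under (A1), Fatou's lemma gives $F(0)=\infty$, so that $\tau_->0$.

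When $\mathcal I=\mathcal I_\mu$, we write $\tau_+(\kappa,\mu)$. This is an upper semicontinuous function of $(\kappa,\mu)$. Indeed, by Lemma 2.1(i) and (iii), convergence of $(\kappa,\mu)$ implies locally uniform convergence of $F$ on $(0,\infty)$, so every positive limit point of minimizers is a minimizer.

## 3. The efficiency bound.

The main result concerns sample sizes of the order of the number of parameters.

THEOREM 3.1. *Let $0<\kappa<\infty$.*

(i) *Under* (A1), $\underline{\mathcal R}\ge\tau_-/\kappa$.

(ii) *There is a sequence of affine-equivariant estimators $\hat V$, not depending on $(\mu_n)$, such that, whenever* (A2) *holds,*

$$\sup_{\sigma,V}\mathrm P_{\sigma,V;\mu_n}[\ell(\hat V,V)>\tau_++\eta]\to0\qquad\text{for all }\eta>0.$$

(iii) *The equality $\tau_-=\tau_+=:\tau^*$ holds for all but countably many $\kappa$. It holds for all $\kappa\ge4$, and for all $\kappa$ if the $\mu_n$ are log-concave. When it holds,* (A1) *and* (A2) *imply*

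$$\mathcal R=\frac{\tau^*}{\kappa}=\frac1{1+\mathcal I(\tau^*)}.$$

PROOF. See Section A.3 for (i) and Section 4.2 for (ii).

For (iii), replacing $\kappa$ by $\kappa'>\kappa$ adds the strictly decreasing function $-(\kappa'-\kappa)\log\tau$ to $F$. Hence $\tau_+(\kappa)\le\tau_-(\kappa')$. The intervals $(\tau_-,\tau_+)$ are therefore disjoint, and only countably many are nonempty.

Next, $F'(s)$ has the sign of $s(1+\mathcal I(s))-\kappa$. By Lemma 2.1, this function is negative for $s<\kappa-1$ and strictly increasing for $s\ge3$. In the log-concave case it is strictly increasing everywhere. The two uniqueness claims follow, and the last claim follows from (i) and (ii). □

Parts (i) and (ii) together show that an unspecified radial law costs nothing asymptotically. The next theorem deals with the two remaining regimes.

THEOREM 3.2. (i) *If $1<\kappa\le\infty$, then $\underline{\mathcal R}\ge1-1/\kappa$ for every sequence of radial laws. In particular, if $n=o(k^2)$, then $\mathcal R=1$ and Tyler's estimator is asymptotically minimax at every sequence of radial laws.*

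(ii) *If $\kappa=0$,* (A2) *holds and $\mathcal I_{\mu_n}(0)\to\mathcal I(0)<\infty$, then $\mathcal R=1/(1+\mathcal I(0))$. This value is approached arbitrarily closely by estimators that do not depend on $(\mu_n)$.*

PROOF. See Section A.4. □

COROLLARY 3.1. *Let $\mu_n=\mu$ have finite Fisher information. The bound* (1.2) *is asymptotically attainable, in the sense that $\underline{\mathcal R}\le1/(1+\mathcal I_\mu(0))$, if and only if $n/k^2\to\infty$. Tyler's estimator is asymptotically minimax if and only if $n/k^2\to0$.*

PROOF. Stam's inequality $1/\mathcal I_\mu(\tau)\ge1/\mathcal I_\mu(0)+\tau$ gives $\mathcal I_\mu(\tau)<\mathcal I_\mu(0)$ for $\tau>0$. Lower semicontinuity of Fisher information gives $\mathcal I_\mu(0+)=\mathcal I_\mu(0)$. Now apply Theorems 3.1 and 3.2, recalling that $\mathcal I_\mu(\tau)>0$. □

Four examples illustrate the bound.

*Uniform distribution on a solid ellipsoid.* Here $-\xi$ is standard exponential and the Fisher information is infinite, but (A1) holds by Lemma 2.1(iv). Let $\phi$ and $\Phi$ be the standard normal density and distribution function. The smoothed density is $e^{x+s/2}\Phi(-(x+s)/\sqrt s)$, and (1.3) becomes

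$$\sqrt\tau\;\mathrm E\big[(\phi/\Phi)(Z-\sqrt\tau)\big]=\kappa .$$

Thus $\tau^*\sim\kappa$ as $\kappa\to\infty$, while $\tau^*\sim(\kappa/\int\phi^2/\Phi)^2$ as $\kappa\to0$. The equation describes the passage from the regular rate $k^2/n$ to the nonregular rate $k^4/n^2$.

*Points on an ellipsoidal surface.* If $\mu$ is a point mass, then $\mathcal I(s)=1/s$. Theorems 3.1(ii) and 3.2(i) give $\mathcal R=(1-1/\kappa)_+$.

*Two shells.* For the uniform law on $\{-1,1\}$, we have $s\mathcal I(s)\to1$ as $s\to0$, while $\mathcal I(1)<1$. Let $\mu=\frac12\mathcal N(-a,b)+\frac12\mathcal N(a,b)$, with $a$ and $b/a^2$ small. By scaling and Lemma 2.1(iii), $s(1+\mathcal I_\mu(s))$ strictly decreases on some open interval. No point of that interval can minimize $F$. The minimax risk therefore jumps at a critical value of $n/k^2$, although the model is smooth.

*Log-normal radii.* If $\mu=\mathcal N(0,b)$, then $\tau^*$ is the positive root of $\tau^2+(1+b-\kappa)\tau=\kappa b$. Table 1 gives the resulting efficiencies.

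TABLE 1
*Largest possible efficiency $1/\mathcal R$ with respect to Tyler's estimator, for $\mu=\mathcal N(0,b)$. The last column is the value given by* (1.2).

| $b$ | $n/p\to0$ | $n/p=1/4$ | $n/p=1$ | $n/p=2$ | $n/p=10$ | $n/p\to\infty$ |
|---|---|---|---|---|---|---|
| 1 | 1 | 1.24 | 1.62 | 1.78 | 1.95 | 2 |
| 0.1 | 1 | 1.32 | 3.70 | 6.74 | 10.10 | 11 |
| 0.01 | 1 | 1.33 | 10.51 | 51.96 | 91.11 | 101 |

## 4. Adaptive and affine-equivariant estimation.

In this section $0<\kappa<\infty$. Setting aside $o(n)$ observations does not change $\kappa$, and we do so without changing notation.

4.1. *Distribution-free selection.* Given shape matrices $W_1,\dots,W_N$ and $m$ observations independent of them, *validation* selects the $W_j$ that minimizes $\sum_{i=1}^m\log(X_i'W_j^{-1}X_i)$. This rule is affine-equivariant and does not depend on the radii.

LEMMA 4.1. *For all $R,\eta>0$, there is $c=c(R,\eta)>0$ such that the following holds for large $k$. If $\Delta(W_j,V)\in\Theta(R)$ for all $j$, then the selected matrix has loss at most $\min_j\ell(W_j,V)+\eta$ with probability at least $1-2Ne^{-cm}$.*

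PROOF. Take $V=I$. The rule minimizes the sample mean of $\frac k2\log(U_i'W_j^{-1}U_i)$. By Lemma A.1, these variables have bounded subexponential norms and mean $\frac12\ell(W_j,I)+O(k^{-1/2})$. Apply Bernstein's inequality and a union bound. □

Call a sequence of estimators $T$ *localized* if, for some $R$, $\mathrm P[\Delta(T,V)\in\Theta(R)]\to1$ uniformly in $(\sigma,V,\mu)$. By (2.1), $V_T$ is localized.

Let $T_1,T_2,\dots$ be countably many localized sequences, and hold out $k$ observations. Apply Lemma 4.1 to $T_1,\dots,T_J$ for each fixed $J$. A diagonal argument yields $J_n\to\infty$ such that the estimator $\hat V$ selected among $T_1,\dots,T_{J_n}$ satisfies

$$\ell(\hat V,V)\le\min_{j\le J_n}\ell(T_j,V)+o_{\mathrm P}(1),\qquad\text{uniformly in }(\sigma,V,\mu). \tag{4.1}$$

4.2. *Arbitrary radial laws.* We start from an oracle that knows the radial law, the scale and the eigenvalues of $v=\log V$. The oracle also observes the process

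$$Y_s:=sv+p^{-1/2}B_s,\qquad0\le s\le\lambda, \tag{4.2}$$

where $B$ is an independent standard Brownian motion in $\mathbb S_0$. Let $\mathcal D_{\alpha,s}$ consist of $X_1,\dots,X_{\lfloor\alpha p\rfloor}$ and $(Y_r)_{r\le s}$. The *orbit prior* is the law of $OvO'$, with $O$ a Haar orthogonal matrix. Let $\bar v_s$ be the posterior mean given $\mathcal D_{\alpha,s}$ under that prior, and let

$$\tilde v:=\lambda^{-1}\int_0^\lambda\bar v_s\,ds.$$

PROPOSITION 4.1. *Fix $\alpha,\lambda,R,\eta,\epsilon>0$ and $\mu'=\nu*\mathcal N(0,\epsilon)$. Under $\mathrm P_{1,e^v;\mu'}$, uniformly in $v\in\Theta(R)$, the inequality $|\tilde v-v|^2\le\tau_+(1/\alpha,\mu')+\eta$ holds with probability tending to one.*

PROOF. See Section A.2. □

Everything the oracle knows can be guessed in $e^{c'n}$ attempts, with $c'$ as small as we like. Lemma 4.1 is strong enough to select among that many candidates.

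PROOF OF THEOREM 3.1(ii). Suppose that $\mu_n\to\mu$ weakly, and fix $\eta>0$. We construct a localized estimator, indexed by finitely many rational constants, whose loss is at most $\tau_++4\eta$ with probability tending to one, uniformly in $(\sigma,V)$.

*Choice of constants.* By upper semicontinuity, there are a rational $\beta\in(0,1/4)$ and a weak neighborhood of $\mu$ such that $\tau_+(\kappa',\mu')\le\tau_++\eta$ whenever $\mu'$ is in that neighborhood and $\kappa\le\kappa'\le\kappa/(1-4\beta)$. Put $R:=5\sqrt{\kappa/\beta}$ and $c:=c(2R,\eta)$. With $h_2$ denoting binary entropy, choose rational $\delta\in(0,\beta)$ and $\lambda>0$ such that

$$h_2(2\delta)+\kappa\lambda R^2<c\beta/2. \tag{4.3}$$

Put $\alpha:=(1-2\beta)(1-2\delta)/\kappa$.

Next choose rational $\epsilon'>\epsilon>0$ and $\gamma>0$, and a finitely supported $\nu$ with rational atoms and weights. We require that $\mu':=\nu*\mathcal N(0,\epsilon)$ lie in the neighborhood and that

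$$\mu_n*\mathcal N(x,\epsilon')\ge(1-\delta)\mu'\qquad\text{for }|x|\le\gamma\text{ and all large }n. \tag{4.4}$$

To see that this is possible, first take $\epsilon$ small. For $|y|\le2\gamma$,

$$\phi_{\epsilon'}(z-y)\ge\sqrt{\epsilon/\epsilon'}\,e^{-2\gamma^2/(\epsilon'-\epsilon)}\phi_\epsilon(z).$$

The constant exceeds $1-\delta/2$ if $\epsilon'$ is close to $\epsilon$ and $\gamma$ is then taken small. Cover almost all the mass of $\mu$ by finitely many disjoint continuity intervals $J$, of positive mass and of length at most $\gamma$. Give $\nu$ one atom in each $J$, with weight close to $\mu(J)$ and smaller than $\mu(J)/(1-\delta/2)$. Since $\mu_n(J)\to\mu(J)$, (4.4) follows.

*The estimator.* Compute Tyler's estimator from $\lceil\beta n\rceil$ observations and use it to standardize the others. By (2.1), with probability tending to one, the standardized observations have shape $e^v$ with $v\in\Theta(R)$. We condition on this preliminary sample and work in the standardized coordinates.

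Hold out $\lceil\beta n\rceil$ further observations. Multiply each remaining $X_i$ by $e^{\sqrt{\epsilon'}Z_i/k}$, with independent standard normal $Z_i$, and call the result the main sample. Form all combinations of:

(a) a number $b\in\gamma\mathbb Z$ within distance $n$ of $k\log\|X_1\|$, where $X_1$ belongs to the main sample;

(b) a subset of the main sample of size $\lfloor\alpha p\rfloor$;

(c) an element of an $n^{-2}$-net, in operator norm, of the diagonal matrices in $\Theta(R)$;

(d) one of $\lceil ne^{p\lambda R^2}\rceil$ independent simulated copies of $(p^{-1/2}B_s)_{s\le\lambda}$.

For each combination, compute $\tilde v$ with radial law $\mu'$. Use the observations (b) divided by $e^{b/k}$, the orbit of (c), and the path (d) in place of $Y$. Select among the matrices $e^{\tilde v}$ by validation. Since $\Theta(R)$ is convex, every $\tilde v$ belongs to it. Hence $\Delta(e^{\tilde v},e^v)\in\Theta(2R)$, and the estimator is localized.

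*The list contains a good candidate.* With probability tending to one, (a) includes the grid point nearest to $k\log\sigma$. For this $b$, the rescaled observations have scale one and a radial law of the form on the left of (4.4). They can therefore be marked independently, with probability $1-\delta$, in such a way that the marked ones are i.i.d. from $\mathrm P_{1,e^v;\mu'}$. With probability tending to one, at least $\lfloor\alpha p\rfloor$ are marked. Take the first $\lfloor\alpha p\rfloor$ of them in (b).

Some $v'$ commuting with $v$, with $\|v-v'\|\le n^{-2}$, has its spectrum in the net (c). By data processing from the case $\nu=\delta_0$, and by (A.2), the Kullback–Leibler divergence between the one-observation laws at $v$ and $v'$ is at most

$$\mathrm E\big[\zeta_{v,v'}+\zeta_{v,v'}^2/(2\epsilon)\big]=O(k/n^2).$$

Up to a total variation error $o(1)$, we may thus assume that these observations were drawn at $v'$.

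Consider the set of paths for which $|\tilde v-v'|^2\le\tau_++2\eta$. By Proposition 4.1, with probability tending to one, the observations are such that this set has probability at least $1/2$ under (4.2) with drift $v'$. The likelihood ratio of that process with respect to the driftless one has second moment $e^{p\lambda|v'|^2}$. By the Cauchy–Schwarz inequality, the set has driftless probability at least $\frac14e^{-p\lambda R^2}$. Hence it contains one of the paths (d), with probability tending to one. By Lemma A.1, the corresponding candidate has loss at most $\tau_++2\eta+o(1)$.

*Conclusion.* The net has $e^{O(k\log n)}=e^{o(n)}$ elements. By (4.3), the list has at most $e^{c\beta n/2+o(n)}$ elements. Lemma 4.1 now gives the announced bound $\tau_++4\eta$.

Apply (4.1) to Tyler's estimator together with the countably many estimators obtained from all admissible rational constants. The result has the required property whenever $\mu_n$ converges weakly. It also has it when $\mathcal I\equiv0$, since then $\tau_+=\kappa$ and (2.1) applies.

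Finally, we use the transformation–retransformation device of [10]. Let $A$ be the matrix whose columns are $k$ further held-out observations. Apply the estimator to the $A^{-1}X_i$ and transform the result back. This is strictly affine-equivariant. The bound is preserved because it is uniform in $(\sigma,V)$. □

4.3. *An explicit estimator for log-concave radial laws.* The preceding estimator requires an exponentially long search. This can be avoided when $\mu$ is log-concave. That class contains all log-concave elliptical densities, as well as the Student and power-exponential ones.

Let $g$ be a maximum of finitely many affine functions on $\mathbb R$ with rational coefficients, with one slope smaller than one and one larger than one. Let $\epsilon>0$ be rational, and multiply each $X_i$ by $e^{\sqrt\epsilon Z_i/k}$. Put $\Omega_T:=V_T^{-1}/(X_1'V_T^{-1}X_1)$ and

$$\mathcal C:=\big\{\Omega:\ e^{-7\sqrt{k/n}}\,\Omega_T\preceq\Omega\preceq e^{7\sqrt{k/n}}\,\Omega_T\big\}.$$

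Let $\hat\Omega$ be the mean of the probability distribution $Q$ on $\mathcal C$ with Lebesgue density proportional to

$$(\det\Omega)^{(n-k-1)/2}\exp\Big\{-\sum_{i=1}^ng\Big(\frac k2(X_i'\Omega X_i-1)\Big)\Big\}. \tag{4.5}$$

Let $\hat V_{g,\epsilon}$ be $\hat\Omega^{-1}$, normalized to have determinant one. This Pitman-type estimator is affine-equivariant and localized. The density (4.5) is log-concave on a convex body, so the polynomial-time samplers of [24] apply to it.

Define $\hat V_{\rm lc}$ by applying the selection (4.1) to $V_T$ and the $\hat V_{g,\epsilon}$. Neither a density nor a cross-information quantity is estimated.

THEOREM 4.1. *Let $0<\kappa<\infty$.*

(i) *If the $\mu_n$ are log-concave, then $\mathcal R=\tau^*/\kappa$, whether or not* (A1) *and* (A2) *hold.*

(ii) *The estimator $\hat V_{\rm lc}$ is affine-equivariant and, for all $\eta>0$,*

$$\sup_{\mu\ \text{log-concave}}\ \sup_{\sigma,V}\ \mathrm P_{\sigma,V;\mu}\big[\ell(\hat V_{\rm lc},V)>\tau_+(\kappa,\mu)+\eta\big]\to0.$$

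PROOF. See Section A.5. □

## 5. Final comments.

The lower bounds remain valid when the center is unspecified, but the upper bounds are proved for a known center. The regime in which $k$ is proportional to $n$ is not covered. At the countably many values of $\kappa$ where the bound jumps, Theorem 3.1 only locates the risk between $\tau_-/\kappa$ and $\tau_+/\kappa$. We do not know whether the bound can be attained in polynomial time for general radial laws.

## APPENDIX

**A.1. Preliminary results.**

PROOF OF LEMMA 2.1. Let $Y:=\xi+\sqrt sZ$ and $a:=\operatorname{Var}(Z\mid Y)$. The score of $Y$ is $\varphi:=-\mathrm E[Z\mid Y]/\sqrt s$, so $s\mathcal I_\mu(s)=1-\mathrm Ea$.

For any input law, the derivative of $\mathrm E\operatorname{Var}(\xi\mid Y)$ with respect to $1/s$ is $-\mathrm E[\operatorname{Var}(\xi\mid Y)^2]$; see [19]. This gives

$$\mathcal I_\mu'(s)=-\mathrm E(1-a)^2/s^2,\qquad (s\mathcal I_\mu(s))'=\mathrm E(a-a^2)/s.$$

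Now $\mathrm Ea^2\le\mathrm EZ^4=3$. If $\mu$ is log-concave, then $a\le1$ by the Brascamp–Lieb inequality [9]. Parts (i) and (ii) follow.

If $\mu_j\to\mu$ weakly, then $(\mu_j*\phi_s')^2/(\mu_j*\phi_s)$ converges pointwise. It is dominated by $\mu_j*(\phi_s'^2/\phi_s)$, which converges pointwise and has integral $1/s$, as does its limit. Generalized dominated convergence gives (iii).

For (iv), the smoothed density is unimodal and bounded by $b$, so $\mathrm E|\varphi|\le2b$. Also $\mathrm E\varphi^4\le3/s^2$. Apply Hölder's inequality $\mathrm E\varphi^2\le(\mathrm E|\varphi|)^{2/3}(\mathrm E\varphi^4)^{1/3}$.

The equality in (v) is de Bruijn's identity, and it needs no moments. Indeed, let $m_r:=\mu*\phi_r$ and let $b_r$ be a real Brownian motion. By Itô's formula, $\log m_r(\xi+b_r)$ has a square-integrable martingale part and the integrable drift $m_r''/m_r-\frac12(m_r'/m_r)^2$. The mean of this drift is $-\frac12\mathcal I_\mu(r)$. For general $\mu$, apply the equality to $\mu*\mathcal N(0,\epsilon)$, let $\epsilon\to0$, and use the lower semicontinuity of mutual information. □

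For $h,v,w\in\mathbb S_0$, put

$$L(h):=\frac k2U'hU,\qquad\zeta_{v,w}:=\frac k2\log\big(U'e^{v/2}e^{-w}e^{v/2}U\big). \tag{A.1}$$

Suppose that $\mu$ has a density, also denoted by $\mu$. Under $\mathrm P_{1,e^w;\mu}$, one observation has a density $f_w(x)$ proportional to $e^{-y}\mu(y)$, where $y=\frac k2\log(x'e^{-w}x)$. Hence, at $X=e^{\xi/k}e^{v/2}U$,

$$\frac{f_w(X)}{f_v(X)}=e^{-\zeta_{v,w}}\,\frac{\mu(\xi+\zeta_{v,w})}{\mu(\xi)}. \tag{A.2}$$

Taking expectations with $\mu>0$ shows that $\mathrm Ee^{-\zeta_{v,w}}=1$. We write $\|\cdot\|_{\psi_1}$ for the subexponential norm.

LEMMA A.1. (i) *The variable $L(h)$ has mean zero and variance $\frac k{k+2}|h|^2$, and $\|L(h)\|_{\psi_1}\le C|h|$. If $\|h_n\|\to0$ and $|h_n|^2\to\tau$, then $L(h_n)\to\mathcal N(0,\tau)$ in law.*

(ii) *Uniformly in $v,w\in\Theta(R)$,*

$$\ell(e^w,e^v)=|v-w|^2+O(k^{-1/2}),\qquad\big\|\zeta_{v,w}-L(v-w)-\tfrac12|v-w|^2\big\|_{\psi_1}=O(k^{-1/2}).$$

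PROOF. (i) Write $U=G/\|G\|$ with $G\sim\mathcal N(0,I)$. In an eigenbasis of $h$, $\frac12G'hG=\frac12\sum_jh_j(G_j^2-1)$. This sum has variance $|h|^2$ and subexponential norm at most $C|h|$, and it is asymptotically normal by Lindeberg's theorem. It equals $L(h)\|G\|^2/k$, where $\|G\|$ is independent of $U$. The claims follow from this independence, Jensen's inequality and Slutsky's lemma.

(ii) Let $M:=e^{v/2}e^{-w}e^{v/2}$, let $D:=\log M\in\mathbb S_0$, and let $M_0$ be the traceless part of $M$. Both $D$ and $M_0$ differ from $v-w$ by $O(1/k)$ in operator norm, hence by $O(k^{-1/2})$ in the norm $|\cdot|$. Since $\ell(e^w,e^v)=|D|^2$, the first claim follows.

Also $\operatorname{tr}M=k+|D|^2+O(k^{-1/2})$, so that

$$y:=\tfrac k2(U'MU-1)=L(M_0)+\tfrac12|D|^2+O(k^{-1/2}).$$

Since $|y|/k=O(k^{-1/2})$ deterministically, $\zeta_{v,w}=\frac k2\log(1+2y/k)=y(1+O(k^{-1/2}))$. Now use (i). □

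**A.2. Mutual information under orbit priors.**

Let $v_n\in\Theta(R)$ satisfy $|v_n|^2\le A$, and draw $v$ from the orbit prior $\pi$ of $v_n$. Given $v$, let the $X_i$ follow $\mathrm P_{1,e^v;\mu_n}$, and let $Y$ be as in (4.2). Put

$$i_n(\alpha,\lambda):=p^{-1}\mathsf I(v;\mathcal D_{\alpha,\lambda}),\qquad t_n(\alpha,\lambda):=\mathrm E|v-\bar v_\lambda|^2,\qquad H(\tau):=\frac12\int_0^\tau(1+\mathcal I(s))\,ds.$$

Comparing $\bar v_\lambda$ with the estimators $0$ and $Y_\lambda/\lambda$ gives $t_n\le\min(A,1/\lambda)$.

PROPOSITION A.1. *Assume* (A1), *and assume that $i_n(0,\cdot)\to\psi$ pointwise. Let $\psi^*(\tau):=\sup_{r\ge0}\{\psi(r)-r\tau/2\}$. Then, for all $\alpha,\lambda\ge0$,*

$$i_n(\alpha,\lambda)\to\min_{0\le\tau\le A}\{\psi^*(\tau)+\lambda\tau/2+\alpha H(\tau)\}. \tag{A.3}$$

The proof relies on two lemmas. The first identifies $H(\tau)$ as the information brought by one more observation when the posterior variance is $\tau$. For a probability distribution $\pi$ on $\Theta(R)$, write $f_\pi:=\int f_w\,\pi(dw)$.

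LEMMA A.2. *Let $\mu_n=\nu_n*\mathcal N(0,\epsilon)$, with $\epsilon>0$ fixed.*

(i) *For all $\pi$ and all $v\in\Theta(R)$, $\int f_v\log^2(f_v/f_\pi)\le C(R,\epsilon)$.*

(ii) *Suppose that $|w_1-w_2|^2\to2\tau$ in probability, for $w_1,w_2$ drawn independently from $\pi_n$. Then $\int\mathrm{KL}(f_v\,\|\,f_{\pi_n})\,\pi_n(dv)\to H(\tau)$.*

PROOF. (i) Since $\log_+^2x\le x$, the negative part of the logarithm contributes at most one. The positive part contributes the Csiszár divergence associated with the convex function $x\log_+^2x$. By convexity, it suffices to bound this divergence when $\pi=\delta_w$.

The model with radial law $\mu_n$ is obtained from the one with radial law $\mathcal N(0,\epsilon)$ by an independent random rescaling. By data processing, we may therefore take $\mu_n=\mathcal N(0,\epsilon)$. Then $\log(f_v/f_w)=\zeta+(2\xi\zeta+\zeta^2)/(2\epsilon)$ with $\zeta=\zeta_{v,w}$. This has bounded moments by Lemma A.1.

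(ii) Draw $v,w_1,w_2,\dots$ independently from $\pi_n$. By Lemma A.1 and the Cramér–Wold device, the exchangeable sequence $(\zeta_{v,w_j})_j$ converges in law to $(\tau+\sqrt\tau Z+\sqrt\tau Z_j)_j$, with independent standard normal $Z,Z_1,Z_2,\dots$.

Convergence in law of exchangeable sequences is equivalent to convergence in law of their directing measures ([1], Section 7). Thus the conditional law $\omega_n$ of $\zeta_{v,w_1}$ given $(v,U)$ converges in law to $\omega:=\mathcal N(\tau+\sqrt\tau Z,\tau)$. By Skorokhod's representation, we may assume that this convergence is almost sure.

Put $q_n(y):=\int e^{-z}\phi_\epsilon(y+z)\,\omega_n(dz)$, and define $q$ from $\omega$ in the same way. The integrand is bounded and continuous in $z$, so $q_n\to q$ pointwise. Since $\mathrm E\int q_n=\mathrm E\int q=1$, Scheffé's lemma gives $\mathrm E\|q_n-q\|_1\to0$.

Let $\xi\sim\mu_n$ be independent of $(\omega_n,Z)$. By (A.2), the ratio $f_{\pi_n}(X)/f_v(X)$ is distributed as $\Lambda_n:=(\nu_n*q_n)(\xi)/\mu_n(\xi)$. Replacing $q_n$ by $q$ and evaluating the Gaussian integral gives

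$$\Lambda_n^0:=\frac{(\nu_n*q)(\xi)}{\mu_n(\xi)}=e^{-\sqrt\tau Z-\tau/2}\,\frac{(\mu_n*\phi_\tau)(\xi+\sqrt\tau Z)}{\mu_n(\xi)}.$$

We have $\mathrm E|\Lambda_n-\Lambda_n^0|\le\mathrm E\|q_n-q\|_1\to0$.

Both logarithms are bounded in $L^2$. For $\Lambda_n$, this is part (i). For $\Lambda_n^0$, the same data processing argument reduces the claim to the pair $\mathcal N(\sqrt\tau Z,\epsilon)$ and $\mathcal N(0,\epsilon+\tau)$. Hence $\mathrm E\log\Lambda_n-\mathrm E\log\Lambda_n^0\to0$. By Lemma 2.1(v),

$$-\mathrm E\log\Lambda_n^0=\frac\tau2+\mathsf I(Z;\xi+\sqrt\tau Z)=\frac12\int_0^\tau(1+\mathcal I_{\mu_n})\to H(\tau).\qquad\square$$

The second lemma is a version of Hopf's formula on a half-line.

LEMMA A.3. *Let $H$ be increasing and concave on $[0,A]$, with Lipschitz derivative. Let $i$ be Lipschitz on $[0,\infty)^2$ and concave in $\lambda$, with $i(0,\cdot)=\psi$. Suppose that $t:=2\partial_\lambda i\in[0,A]$ and $\partial_\alpha i=H(t)$ almost everywhere. Then $i$ equals the right-hand side $u$ of* (A.3).

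PROOF. Let $i^\delta$ and $t^\delta$ be smooth averages of $i$ and $t$ over shifts in $[0,\delta]^2$. Then $e^\delta:=H(t^\delta)-\partial_\alpha i^\delta$ is nonnegative by Jensen's inequality, and it tends to zero locally in $L^1$.

Let $r(s)$ be an increasing $C^1$ path with $r(0)=\lambda$. Write $t_s$ and $e_s$ for the values of $t^\delta$ and $e^\delta$ at $(\alpha-s,r(s))$. Differentiating $i^\delta(\alpha-s,r(s))$ gives

$$i(\alpha,\lambda)=\psi(r(\alpha))+\int_0^\alpha\big[H(t_s)-\tfrac12\dot r(s)t_s-e_s\big]ds+O(\delta). \tag{A.4}$$

First take $\dot r=2H'(\tau)$, for a fixed $\tau$. By concavity, the integrand is at most $H(\tau)-\tau H'(\tau)$. Since $\psi(r)\le\psi^*(\tau)+r\tau/2$, we obtain $i\le u$.

Next let $r$ solve $\dot r=2H'(t_s)$. Choose a supergradient $\tau_0/2\in[0,A/2]$ of $\psi$ at $r(\alpha)$, so that $\psi(r(\alpha))=\psi^*(\tau_0)+r(\alpha)\tau_0/2$. Then (A.4) and concavity give

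$$\begin{aligned}i(\alpha,\lambda)&=\psi^*(\tau_0)+\frac{\lambda\tau_0}2+\int_0^\alpha\big[H(t_s)+H'(t_s)(\tau_0-t_s)-e_s\big]ds+O(\delta)\\&\ge u(\alpha,\lambda)-\int_0^\alpha e_s\,ds+O(\delta).\end{aligned}$$

The velocity $2H'(t^\delta)$ is bounded and nondecreasing in $r$, so $\partial r(s)/\partial\lambda\ge1$. For any bounded interval $J$, a change of variables therefore bounds $\int_J\int_0^\alpha e_s\,ds\,d\lambda$ by the integral of $e^\delta$ over a fixed compact set. Letting $\delta\to0$ gives $\int_J(i-u)\,d\lambda\ge0$. Both functions are continuous in $\lambda$, so $i=u$. □

PROOF OF PROPOSITION A.1. In Steps 1–3, we assume that $\mu_n=\nu_n*\mathcal N(0,\epsilon)$.

*Step 1: concentration.* We have $i_n=\mathrm EG_n$, where

$$G_n(\alpha,\lambda):=-\frac1p\log\int\prod_{i\le\alpha p}\frac{f_w(X_i)}{f_v(X_i)}\;e^{\sqrt p\langle w-v,B_\lambda\rangle-p\lambda|w-v|^2/2}\,\pi(dw).$$

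By orthogonal invariance, the conditional law of $G_n$ given $v$ does not depend on $v$.

Deleting $X_i$ changes $pG_n$ by $\log(f_v/f_{\pi'})(X_i)$, where $\pi'$ is the posterior without $X_i$. This change is bounded in $L^2$, by Lemma A.2(i). Moreover, $pG_n$ is $2\sqrt{Ap}$-Lipschitz in $B_\lambda$. The Efron–Stein and Gaussian Poincaré inequalities give $\operatorname{Var}G_n=O(1/p)$.

Itô's formula yields the pathwise form [29] of Duncan's identity [14]:

$$G_n(\alpha,\lambda')-G_n(\alpha,\lambda)=\frac12\int_\lambda^{\lambda'}|v-\bar v_s|^2ds+p^{-1/2}\int_\lambda^{\lambda'}\langle v-\bar v_s,dB_s\rangle .$$

Consequently $\partial_\lambda i_n=t_n/2$, and

$$\int_\lambda^{\lambda'}|v-\bar v_s|^2ds=2\{i_n(\alpha,\lambda')-i_n(\alpha,\lambda)\}+o_{\mathrm P}(1). \tag{A.5}$$

*Step 2: geometry of the posterior.* The function $i_n$ is concave and $A/2$-Lipschitz in $\lambda$. The increments

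$$\mathsf I(v;X_{m+1}\mid X_1,\dots,X_m,Y_\lambda)=\mathsf I(v;X_{m+1})-\mathsf I(X_1,\dots,X_m,Y_\lambda;X_{m+1})$$

are nonincreasing in $m$, and they are bounded by Lemma A.2(i). Hence any subsequence of $(i_n)$ has a further subsequence converging to a Lipschitz, separately concave function $i$.

Fix an interior point $(\alpha,\lambda)$ at which $i$ is differentiable, and let $t:=2\partial_\lambda i$ there. By concavity, the increment at $m=\lfloor\alpha p\rfloor$ converges to $\partial_\alpha i$. For the same reason,

$$t_n(\alpha,\lambda)\to t,\qquad\lim_{\delta\downarrow0}\limsup_n\{t_n(\alpha,\lambda)-t_n(\alpha,\lambda+\delta)\}=0. \tag{A.6}$$

For $s\ge\lambda$, $\mathrm E|\bar v_s-\bar v_\lambda|^2=t_n(\alpha,\lambda)-t_n(\alpha,s)$. Take $\lambda'=\lambda+\delta$ in (A.5), divide by $\delta$ and use (A.6). This shows that $|v-\bar v_\lambda|^2\to t$ in probability.

Let $\Sigma$ be the posterior covariance operator given $\mathcal D_{\alpha,\lambda}$. From $Y_{\lambda+\delta}-Y_\lambda$, the coordinate of $v$ along the leading eigenvector of $\Sigma$ can be estimated with mean square error $1/(p\delta)$. Therefore

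$$t_n(\alpha,\lambda+\delta)\le t_n(\alpha,\lambda)-\mathrm E\|\Sigma\|+1/(p\delta),$$

and (A.6) gives $\mathrm E\|\Sigma\|\to0$. If $w_1,w_2$ are independent draws from the posterior, then

$$\mathrm E\langle w_1-\bar v_\lambda,w_2-\bar v_\lambda\rangle^2=\mathrm E\operatorname{tr}\Sigma^2\le A\,\mathrm E\|\Sigma\|\to0.$$

Each $|w_j-\bar v_\lambda|$ has the law of $|v-\bar v_\lambda|$. Hence $|w_1-w_2|^2\to2t$ in probability.

*Step 3: the equation.* Along further subsequences, the random posteriors almost surely satisfy the hypothesis of Lemma A.2(ii), with $\tau=t$. By that lemma and bounded convergence, the increment at $m=\lfloor\alpha p\rfloor$ tends to $H(t)$. Thus $\partial_\alpha i=H(2\partial_\lambda i)$ almost everywhere. Lemma 2.1(i), applied to $\nu_n$, shows that $H$ satisfies the conditions of Lemma A.3. This proves (A.3).

*Step 4: removing the smoothing.* For general $\mu_n$, let $i_n^\epsilon$ correspond to the observations $X_i^\epsilon:=e^{\sqrt\epsilon Z_i/k}X_i$. The sample $X$ is a function of $(X^\epsilon,Z)$, and

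$$\mathsf I(v;Z\mid X^\epsilon,Y)\le\mathsf I(Z;X^\epsilon\mid v,Y)=\lfloor\alpha p\rfloor\,\mathsf I(Z_1;\xi_1+\sqrt\epsilon Z_1).$$

The chain rule and Lemma 2.1(v) give

$$0\le i_n-i_n^\epsilon\le\frac\alpha2\int_0^\epsilon\mathcal I_{\mu_n}.$$

Under (A1), $\mathcal I$ is integrable at zero, so $\frac12\int_0^\tau(1+\mathcal I(\epsilon+s))\,ds\to H(\tau)$ uniformly on $[0,A]$. Let $n\to\infty$ and then $\epsilon\to0$. □

PROOF OF PROPOSITION 4.1. The law of $|\tilde v-v|$ is constant on orbits. It therefore suffices to consider an arbitrary sequence of orbit priors. Passing to a subsequence, assume that $i_n(0,\cdot)\to\psi$, and denote the limit in (A.3) by $i$. Let $\tau_0$ attain the minimum at $(\alpha,0)$. By Jensen's inequality and (A.5),

$$|\tilde v-v|^2\le\frac2\lambda\{i(\alpha,\lambda)-i(\alpha,0)\}+o_{\mathrm P}(1)\le\tau_0+o_{\mathrm P}(1).$$

Since $\psi'(r)\le1/(2r)$, the supremum defining $\psi^*(\tau)$ is attained at some $r\le1/\tau$. The convex function $\psi^*$ thus has a subgradient at least $-1/(2\tau)$ at every $\tau>0$. Hence $\psi^*(\tau)+\frac12\log\tau$ is nondecreasing. With $F$ associated with $(1/\alpha,\mu')$,

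$$\psi^*(\tau)+\alpha H(\tau)=\big[\psi^*(\tau)+\tfrac12\log\tau\big]+\tfrac\alpha2F(\tau)+\text{constant}.$$

If $\tau_0$ exceeded the largest minimizer of $F$, moving to that minimizer would strictly decrease this expression. Thus $\tau_0\le\tau_+(1/\alpha,\mu')$. □

**A.3. The lower bound.**

We first relate Bayes risks to $\underline{\mathcal R}$.

LEMMA A.4. *Put a prior on $(\sigma,V)$. Let $u=u(\sigma,V)$ be a symmetric matrix such that $|u-\log V|^2=o_{\mathrm P}(\kappa_n)$ and $|u|^2/\kappa_n\to\rho\in(0,\infty)$ in $L^1$. Then*

$$\underline{\mathcal R}\ge\liminf_n\kappa_n^{-1}\,\mathrm E\big|u-\mathrm E[u\mid X_1,\dots,X_n]\big|^2.$$

PROOF. Given $\hat V$, let $\hat u$ be the projection of $\log\hat V$ onto the ball of radius $\sqrt{2\rho\kappa_n}$. This ball contains $\log V$ with probability tending to one. Hence

$$|\hat u-u|^2/\kappa_n\le\min\{\ell(\hat V,V)/\kappa_n,8\rho\}+o_{\mathrm P}(1).$$

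The left-hand side is uniformly integrable, so we may take expectations. □

PROOF OF THEOREM 3.1(i). Fix $\rho>\kappa$. Let $\Gamma$ be a centered Gaussian element of $\mathbb S_0$ whose covariance is $\rho/p$ times the identity. Write $\Gamma=ODO'$, with $O$ Haar and independent of the diagonal matrix $D$. Then $|D|^2\to\rho$ in probability. By the standard norm bound for Gaussian symmetric matrices [11], there is an $R$ such that $D\in\Theta(R)$ with probability tending to one.

Take $v=\Gamma$ in (4.2). Then $\mathsf I(\Gamma;Y_r)=\frac p2\log(1+\rho r)$. The capacity bound for Gaussian channels gives

$$\mathsf I(D;Y_r)\le\mathsf I(D;Y_r\mid O)\le\frac k2\log(1+p\rho r)=o(p).$$

Hence $p^{-1}\mathsf I(\Gamma;Y_r\mid D)\to\frac12\log(1+\rho r)$.

For each value of $D$, the same capacity bound shows that its orbit prior satisfies $i_n(0,r)\le\frac12\log(1+r|D|^2)$. The gap in this inequality is nonnegative and, by the preceding limit, has mean tending to zero. A diagonal argument over rational $r$, and the Lipschitz property of $i_n(0,\cdot)$, therefore provide deterministic $v_n\in\Theta(R)$ with

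$$|v_n|^2\to\rho,\qquad i_n(0,r)\to\psi(r):=\tfrac12\log(1+\rho r)\quad\text{for all }r\ge0.$$

For this $\psi$, we have $\psi^*(\tau)=\frac12\{\log(\rho/\tau)-1+\tau/\rho\}$ when $\tau\le\rho$, and $\psi^*(\tau)=0$ otherwise. With $\alpha=1/\kappa$, Proposition A.1 gives

$$i_n(n/p,\lambda)\to C+\frac\alpha2\min_{0<\tau\le\rho}\{F(\tau)+\kappa(\lambda+1/\rho)\tau\},$$

where $C$ does not depend on $\lambda$. We may use $n/p$ in place of $\alpha$ because $i_n$ is monotone in $\alpha$ and its limit is continuous.

Let $\tau_{\lambda,\rho}$ attain this minimum. Duncan's identity $\partial_\lambda i_n=t_n/2$ holds for any radial law, by conditioning on the observations. Since $t_n$ is nonincreasing in $\lambda$,

$$\liminf_nt_n(n/p,0)\ge\lim_n\frac2\lambda\{i_n(n/p,\lambda)-i_n(n/p,0)\}\ge\tau_{\lambda,\rho}.$$

Lemma A.4, with $u=v$, yields $\underline{\mathcal R}\ge\tau_{\lambda,\rho}/\kappa$. As $\lambda\to0$ and $\rho\to\infty$, the $\tau_{\lambda,\rho}$ stay in $(0,\kappa]$ and their limit points minimize $F$. Hence $\underline{\mathcal R}\ge\tau_-/\kappa$. □

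**A.4. Small and large samples.**

PROOF OF THEOREM 3.2(i). Every radial law is obtained from $\delta_0$ by independent random rescaling, so it suffices to treat $\mu_n=\delta_0$.

Give $\Omega:=\sigma^{-2}V^{-1}$ the Wishart prior with $d:=\lceil n/\rho\rceil$ degrees of freedom and mean $I$. Since $d/k\to\infty$, the standard bounds [11] give $\mathrm P[\|\Omega-I\|>\eta]\le2e^{-c_\eta d}$ for every $\eta>0$ and large $n$. The diagonal entries of $\Omega^{-1}$ are distributed as $d/\chi^2_{d-k+1}$, so $\mathrm E\|\Omega^{-1}\|^4\le Ck^4$. Together these give $\mathrm E\|\Omega^{-1}\|^2\to1$.

The matrix $u:=I-\Omega$ satisfies the conditions of Lemma A.4. Indeed, the Wishart moment formulas give $|u|^2/\kappa_n\to\rho$ in $L^1$. Further, $\log V$ is the traceless part of $-\log\Omega$, we have $|u+\log\Omega|=O_{\mathrm P}(\|u\|\,|u|)$, and the scalar part of $u$ has squared norm $O_{\mathrm P}(1/d)=o_{\mathrm P}(\kappa_n)$.

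The directions $S_i:=X_i/\|X_i\|$ have density proportional to $(\det\Omega)^{1/2}(S_i'\Omega S_i)^{-k/2}$. The norms reveal the $n$ linear functionals $S_i'\Omega S_i=\|X_i\|^{-2}$. Hence the posterior lives on the positive definite part of an affine subspace of dimension $q\ge p+1-n$. There it has density proportional to $e^{-K}$, with

$$K(\Omega):=-\frac{n+d-k-1}2\log\det\Omega+\frac d2\operatorname{tr}\Omega .$$

This density vanishes to high order at the boundary. Let $\mathrm E_X$ denote posterior expectation, and take derivatives within the subspace. Integration by parts gives

$$\mathrm E_X\langle\Omega-\mathrm E_X\Omega,\nabla K\rangle=q,\qquad\mathrm E_X|\nabla K|^2=\mathrm E_X\operatorname{tr}\nabla^2K\le q(n+d)\,\mathrm E_X\|\Omega^{-1}\|^2.$$

By the Cauchy–Schwarz and Jensen inequalities,

$$\mathrm E|\Omega-\mathrm E_X\Omega|^2\ge\frac{p+1-n}{(n+d)\,\mathrm E\|\Omega^{-1}\|^2}.$$

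Thus $\underline{\mathcal R}\ge(1-1/\kappa)/(1+1/\rho)$. Let $\rho\to\infty$. The statement about Tyler's estimator follows from (2.1). □

PROOF OF THEOREM 3.2(ii). *Lower bound.* Let $\sigma=1$, and let $v=\log V$ be centered Gaussian in $\mathbb S_0$ with covariance $\rho/n$ times the identity. The score at $v$ in the direction $h$ is $(1-\mu_n'/\mu_n)(\xi)\,L(\tilde h)$, where

$$\tilde h:=\int_{-1/2}^{1/2}e^{sv}he^{-sv}\,ds\in\mathbb S_0,\qquad|\tilde h|\le e^{\|v\|}|h|.$$

The information matrix of one observation thus has trace at most $p(1+\mathcal I_{\mu_n}(0))e^{2\|v\|}$. Gaussian concentration gives $\mathrm Ee^{2\|v\|}\to1$.

The multivariate van Trees inequality [18] bounds the quadratic Bayes risk from below by $p^2$ divided by the trace of the sum of the mean sample information and the prior information. Here this bound is $\kappa_n/(1+\mathcal I(0)+1/\rho+o(1))$. Apply Lemma A.4 and let $\rho\to\infty$.

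*Upper bound.* Fix $\kappa_0,\eta>0$. Split the sample into $N\sim\kappa_0/\kappa_n$ blocks of size $\lceil p/\kappa_0\rceil$. On block $j$, compute the estimator $T_j$ of Theorem 3.1(ii). Let $\chi$ be Huber's convex function, equal to $x^2/2$ up to the threshold $c:=2\sqrt{\kappa_0+\eta}$ and linear beyond it. Let $\hat V$ minimize $W\mapsto\sum_j\chi(\ell(T_j,W)^{1/2})$.

By equivariance, take $V=I$. Put $\Delta_j:=\log T_j$ and $\tau':=\tau_+(\kappa_0)+\eta\le c^2/4$. The number $N'$ of indices with $|\Delta_j|^2\le\tau'$ satisfies $N'/N\to1$ in probability. The $\Delta_j$ are independent, traceless and orthogonally invariant in law. Hence

$$S:=\sum_j\min(1,c/|\Delta_j|)\,\Delta_j$$

has mean zero and satisfies $\mathrm E|S|^2\le N(\tau'+o(1))$.

Along any unit-speed geodesic from $I$, the criterion is convex, with initial slope at least $-|S|$. By nonpositive curvature, its second derivative is at least $N'$ up to distance $c/2$. Therefore $\ell(\hat V,I)\le|S|^2/N'^2$ on the event $|S|/N'<c/2$, whose probability tends to one. Thus

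$$\overline{\mathcal R}\le\frac{\tau'}{\kappa_0}\le\frac1{1+\mathcal I(\kappa_0)}+\frac\eta{\kappa_0}.$$

Let $\eta\to0$ and then $\kappa_0\to0$. □

**A.5. Log-concave radial laws.**

PROOF OF THEOREM 4.1. We argue along subsequences and take the $\mu_n$ centered. A log-concave density with standard deviation $b$ is bounded by $1/b$ and has exponential tails on the scale $b$, with universal constants [24]. There are three cases.

(a) The variances tend to infinity. By Lemma 2.1(iv), (A1) holds and $\mathcal I\equiv0$.

(b) The $\mu_n$ converge to a nondegenerate law. By Lemma 2.1(iv), (A1) holds.

(c) The $\mu_n$ converge to a point mass. Then $\tau^*=(\kappa-1)_+$.

Part (i) follows from Theorem 3.1, with Theorem 3.2(i) supplying the lower bound in case (c).

In all three cases, Lemma 2.1(ii) gives $\tau_+(\kappa,\mu_n)\to\tau^*$. In case (a), part (ii) follows from (2.1) and (4.1). It remains to treat $\mu_n\to\mu$. Fix $\eta>0$. Choose $\epsilon$ so that $\mu^\epsilon:=\mu*\mathcal N(0,\epsilon)$ satisfies $\tau:=\tau_+(\kappa,\mu^\epsilon)\le\tau^*+\eta$.

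*The working model.* Consider the density proportional to $(\det\Omega)^{1/2}\exp\{-g(\frac k2(x'\Omega x-1))\}$. Its radial law $m_k$ has density proportional to $e^{y-g(z_k(y))}$, where $z_k(y):=\frac k2(e^{2y/k}-1)$.

We have $y\le z_k(y)\to y$ and $|z_k(y)|\le|y|e^{2|y|/k}$. Also, $g$ has affine minorants with positive slopes on both sides of one. Dominated convergence and the uniform exponential tails give

$$\mathrm{KL}(\mu_n*\mathcal N(0,\epsilon)\,\|\,m_k)\to\delta:=\mathrm{KL}(\mu^\epsilon\,\|\,m),\qquad m(y)\propto e^{y-g(y)}.$$

The convex function $y-\log\mu^\epsilon(y)$ is an increasing limit of maxima of finitely many tangents. By monotone convergence and a rational perturbation of the coefficients, $g$ can be chosen to make $\delta$ arbitrarily small.

*Two posteriors.* By equivariance, the law of $\ell(\hat V_{g,\epsilon},V)$ does not depend on $\Omega_0:=\sigma^{-2}V^{-1}$. We may thus draw $\Omega_0$ from the Wishart prior with $d:=\lceil k^{3/2}\rceil$ degrees of freedom and mean $I$. Let $P$ and $Q'$ be the posteriors given the rescaled observations, under the true and working models respectively. By the chain rule,

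$$\mathrm E\,\mathrm{KL}(P\,\|\,Q')\le n(\delta+o(1)). \tag{A.7}$$

By (2.1), with probability tending to one, $\mathcal C$ contains $\Omega_0$, has diameter $O(1)$ for $|\cdot|$, and lies within operator distance $O(k^{-1/4})$ of $I$. The last two properties depend only on the data and have two consequences.

First, the Hessian of the negative log-density of $Q$ is at least $n/2$. Talagrand's transport inequality for strongly log-concave measures [8, 26] then shows that the means of $Q$ and of any $P'$ are at squared distance at most $\frac4n\mathrm{KL}(P'\|Q)$.

Second, the log-density of $Q'(\cdot\mid\mathcal C)$ with respect to $Q$ equals $\frac d2(\log\det\Omega-\operatorname{tr}\Omega)$ up to a constant. Its oscillation on $\mathcal C$ is $O(dk^{1/4})=o(n)$. Hence $\mathrm{KL}(P'\|Q)\le\mathrm{KL}(P'\|Q')+o(n)$ for every $P'$ carried by $\mathcal C$.

*Comparison with Section 4.2.* That section provides a localized estimator $T$, based on the rescaled observations, such that $\ell(T,V)\le\tau+\eta$ with probability tending to one. Put $\tilde\Omega:=c_nT^{-1}$, where $k\log c_n:=\mathrm E\log\det\Omega_0$. By Bartlett's decomposition [2], $\log\det\Omega_0$ has variance $O(k/d)$. Since also $\|\Omega_0-I\|\to0$ in probability,

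$$|\tilde\Omega-\Omega_0|^2=\ell(T,V)+o_{\mathrm P}(1).$$

Define

$$\mathcal B:=\{\Omega\in\mathcal C:\ |\Omega-\tilde\Omega|^2\le\tau+2\eta,\ |\Omega-\hat\Omega|^2\ge\tau+3\eta\}.$$

If $P(\mathcal B)>0$, then $P':=P(\cdot\mid\mathcal B)$ has total variance at most $\tau+2\eta$. Its mean is therefore at squared distance at least $\eta$ from $\hat\Omega$. Also, $P(\mathcal B)\,\mathrm{KL}(P'\|Q')\le\mathrm{KL}(P\|Q')+\log2$. The two consequences above give

$$\eta\le\frac{4\{\mathrm{KL}(P\|Q')+\log2\}}{n\,P(\mathcal B)}+o(1).$$

By (A.7), $\limsup_n\mathrm P[\Omega_0\in\mathcal B]\le4\delta/\eta$.

Finally, $\ell(\hat V_{g,\epsilon},V)\le(1+o_{\mathrm P}(1))|\hat\Omega-\Omega_0|^2$. Together with (4.1), this gives

$$\limsup_n\ \sup_{\sigma,V}\ \mathrm P_{\sigma,V;\mu_n}\big[\ell(\hat V_{\rm lc},V)>\tau^*+5\eta\big]\le4\delta/\eta .$$

The left-hand side does not depend on $g$, and $\delta$ is arbitrarily small. This proves (ii). □
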